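\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}\newcommand{\Z}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathbb G}\newcommand{\OO}{\mathcal O}\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}\newcommand{\JJ}{\mathcal J}\newcommand{\cA}{\mathcal A}
\newcommand{\bd}{\mathbf d}\newcommand{\bm}{\mathbf m}\newcommand{\bq}{\mathbf q}
\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}
\newcommand{\ovl}{\overline}\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
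\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\GK}{GKdim}\DeclareMathOperator{\dv}{div}

\title{Noetherian Algebras Birational to the Sklyanin Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Artin's programme for noncommutative surfaces asks for the graded algebras in each birational class. We answer this for the generic class, in characteristic zero.

Let $S$ be a 3-dimensional Sklyanin algebra that is infinite over its centre, and let $R$ be any connected graded noetherian domain with the same function skewfield. We prove that $\GK R=3$ and that, up to Veronese rings and equivalence of orders, $R$ is a blowup of $S^{(3)}$ in at most eight points or a Van den Bergh quadric. If $R$ is a maximal order, it has a central element of positive degree and, up to Veronese rings, it is the endomorphism ring of a rank one reflexive module over one of these algebras. The classifications of Rogalski, Sierra, Stafford and Hipwood required $R$ to be a subring or an overring of a known algebra.
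\end{abstract}

\section{Introduction}

Artin's programme \cite{Ar} has two halves: to list the birational classes of noncommutative projective surfaces, and to describe the algebras within each class. This paper treats the second half for the class of the Sklyanin algebra.

\subsection{First definitions}

The field $\kk$ is algebraically closed of characteristic zero. An algebra $R=\bigoplus_{n\ge0}R_n$ is \emph{connected graded (cg)} if $R_0=\kk$ and each $R_n$ is finite dimensional. Its Veronese rings are $R^{(n)}=\bigoplus_iR_{ni}$. A cg noetherian domain has a graded quotient ring $Q_{\gr}(R)=D_{\gr}(R)[z^{\pm1};\alpha]$. Two such domains are \emph{birational} if their division rings $D_{\gr}$ are isomorphic over $\kk$. Orders $R,R'$ in the same quotient ring are \emph{equivalent} if $aRb\subseteq R'$ and $a'R'b'\subseteq R$ for some nonzero $a,b,a',b'$. A \emph{maximal order} is one that is maximal in its equivalence class.

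\begin{hypothesis}[Standing Assumption]
$S$ is a 3-dimensional Sklyanin algebra with central element $g\in S_3$, and $S/gS$ is the twisted homogeneous coordinate ring $B(E,\mathcal L,\sigma)$ of a smooth elliptic curve, with $|\sigma|=\infty$. We put $T=S^{(3)}$, $\tau=\sigma^3$ and $D=D_{\gr}(S)$.
\end{hypothesis}

An \emph{elliptic algebra of degree $d\geq1$} is a cg domain $U$ with a central $g\in U_1$ such that $U/gU\cong B(E,\MM,\tau)$ and $\deg\MM=d$. Two families of these are known to be birational to $S$.
\begin{itemize}
\item The \emph{blowups} $T(\bd)\subseteq T$, for $\bd$ effective of degree at most 8 \cite{Ro,RSS2}. For $\deg\bd\le7$ this ring is generated by the elements of $T_1$ whose images mod $g$ vanish on $\bd$.
\item The \emph{quadrics} \cite{VdB,RSS5}. These are the 2-Veronese rings of the factors, by a nonzero central quadratic element $\Omega$, of a 4-dimensional Sklyanin algebra attached to $E$ and a translation with square $\tau$. They have degree 8.
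\end{itemize}

\subsection{The main results}

\begin{theorem}[Theorem~\ref{main}]\label{intro main}
Let $R$ be a cg noetherian domain birational to $S$. Then $\GK R=3$. Moreover there are $n,e\ge1$ such that $R^{(n)}$ is isomorphic to an order equivalent to $U^{(e)}$, where $U$ is a blowup $T(\bd)$ or a quadric.
\end{theorem}

Nothing is assumed about the growth of $R$, its homological properties, its centre or the automorphism $\alpha$. In particular, $D[z^{\pm1};\alpha]$ has no cg noetherian order unless a power of $\alpha$ is inner. For maximal orders the equivalence can be removed.

\begin{cor}[Corollary~\ref{max}]
If $R$ is also a maximal order, then $R$ has a central element of positive degree, and $R^{(n)}\cong\End_U(P)^{(e)}$ for some $n,e\geq1$ and some graded reflexive $U$-module $P$ of rank one.
\end{cor}

\subsection{History and motivation}

Rogalski \cite{Ro} classified the maximal orders in $T$ generated in degree one. Rogalski, Sierra and Stafford \cite{RSS3} removed the condition on generators, and Hipwood \cite{Hi} passed from $T$ to $S$. Blowing down was developed in \cite{RSS4}, the overrings of $T$ and of the quadrics were studied in \cite{RSS5}, and Cremona transformations were constructed in \cite{PV,RSS6}. Both \cite{Hi} and \cite{RSS5} name the classification of all algebras birational to $S$ as the aim of this work. The list in Theorem~\ref{intro main} agrees with the list of minimal models predicted in \cite{RSS5}. Rains \cite{Ra1} has built a birational geometry for the surfaces obtained by blowing up planes and ruled surfaces. In \cite{Ra2} he constructs moduli spaces of elliptic algebras and conjectures that del Pezzo surfaces account for all their points.

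All of this work starts from an algebra or a surface that is already known to contain $E$ as a divisor. Our main task is to find that structure in an arbitrary $R$. The answer is more rigid than for a commutative function field. There the algebras of GK-dimension 3 include na\"ive blowups \cite{RSt,Si}, and noetherian algebras of GK-dimension 4 also occur \cite{RSi}.

\subsection{The proofs and layout}

Sections~\ref{bg} and~\ref{prelim} contain background and preliminary results. The key fact there is an Abel--Jacobi relation: the restriction to $E$ of a $T$-module determines its Euler characteristic, because $\tau$ has infinite order. Relations of this kind go back to \cite{Aj,DV}.

In Section~\ref{growth} we apply this relation to all the modules $R_nT$ at once, and so compute the growth of $R$. Section~\ref{model} uses the result to construct an algebra with a central element of degree one. The count there imitates Siu's criterion for bigness \cite[Theorem~2.2.15]{La}. Section~\ref{ell} shows that this algebra is equivalent to an elliptic algebra. The idea is that complete families of ideals must degenerate along $E$, which is suggested by the affine moduli spaces of \cite{DV,NS}.

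Section~\ref{class} classifies the elliptic algebras birational to $S$. In degree at most 3 it follows Pinkham's method \cite{Pi} inside Rains's moduli space. That case is close to \cite{EG,Ra2}, and we claim no novelty for it. Section~\ref{final} proves that a power of $\alpha$ is inner and completes the classification.

\section{Background}\label{bg}

Put $K=\kk(E)$. The automorphism $\tau$ is a translation, and we also regard it as an element of $\Pic^0E$. Write $\bd^\tau=\tau^{-1}(\bd)$ and $[\bd]_n=\bd+\bd^\tau+\dots+\bd^{\tau^{n-1}}$. For $\deg\bm\geq1$ set $\MM_n=\OO([\bm]_n)$ and
\[B(\bm)=\textstyle\bigoplus_{n\ge0}H^0(E,\MM_n)t^n\subset K[t^{\pm1};\tau].\]
The symbol $\doteq$ means equality in high degrees. Modules are right modules unless stated otherwise, and $H^i$ of a graded module is cohomology in $\qgr$. The first theorem holds for any elliptic curve and any translation of infinite order.

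\begin{theorem}\label{curves}
\begin{enumerate}[(1)]
\item \cite{AS}, \cite[Theorem~3.1]{RSS3}. Let $C$ be a finitely generated cg order in $K[t^{\pm1};\tau]$. There are divisors $\bm$ and $\by\ge0$ with $C_n=H^0(\MM_n(-\by))t^n$ for $n\gg0$. Nonzero ideals of $C$ have finite codimension, $C$ is equivalent to $B(\bm)$, and $\FF\mapsto\bigoplus H^0(\FF\otimes\MM_n)$ identifies coherent sheaves on $E$ with $\qgr C$. We call $\deg\bm$ the \emph{degree} of $C$.
\item \cite[Lemma~6.14]{RSS3}. If a finitely generated $C$-submodule $P$ of $K[t^{\pm1};\tau]$ has sheaf $\OO(\bq)$, then $\End P\subseteq B(\bm+\bq-\bq^\tau)$.
\item \cite{RSS1}, \cite[Lemma~8.6]{RSS3}. Any graded subalgebra $C\ne\kk$ of $B(\bm)$ is noetherian, and $B(\bm)$ is a noetherian $C$-bimodule.
\end{enumerate}
\end{theorem}

For a graded $\kk[g]$-module $M$ write $M^\circ=M[g^{-1}]_0$. Put $A=T^\circ$ and $A_n=T_ng^{-n}$. Setting $\nu=-n$ on $A_n\setminus A_{n-1}$ defines a valuation $\nu$ on $D$, with $\gr D=K[t^{\pm1};\tau]$. We call the image $\bar x\in\gr D$ the \emph{symbol} of $x$. For a subspace $X\subseteq D$ let
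$\wt X=\bigoplus_n\{x\in X:\nu(x)\ge-n\}g^n$.
The \emph{$g$-divisible hull} of a graded $\kk[g]$-submodule $M\subseteq\wt D$ is $\wh M=\wt{M^\circ}$, and $\ovl M$ is the image of $M$ in $\wt D/g\wt D=\gr D$.

\begin{definition}
A \emph{model} is an algebra $U=\wt{U^\circ}$, where $U^\circ$ is an order in $D$ and $\ovl U$ lies in some $B(\bm)$. Its degree is that of $\ovl U$. It is \emph{almost elliptic} if $\bm$ can be chosen so that the \emph{defect} $\delta=\dim B(\bm)/\ovl U$ is finite.
\end{definition}

An almost elliptic model of degree $d$ has $\dim U_n=h_d(n)-\delta$ for $n\gg0$, where
\[h_d(n)=1+dn(n+1)/2.\]
It is elliptic when $\delta=0$. Two models are equivalent exactly when the rings $U^\circ$ are.

\begin{prop}\label{models}
\cite[Section~2]{RSS3}, \cite[Section~8]{AZ1}. Let $U$ be a model.
\begin{enumerate}[(1)]
\item $U$ is strongly noetherian. If it is almost elliptic, it satisfies $\chi$.
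\item If $P\subseteq\wt D$ is a nonzero finitely generated graded $U$-module, so is $\wh P$. The ring $\End\wh P$ contains $\End P$ and is a model equivalent to $U$.
\item Models $U\subseteq U'$ are equivalent if and only if $\ovl U$ and $\ovl{U'}$ are.
\end{enumerate}
\end{prop}

\begin{theorem}\label{known}
\begin{enumerate}[(1)]
\item \cite{ATV2}. $A$ is simple and hereditary. Also $K_0(\qgr T)=K_0(\qgr S)=\Z[s]/(1-s)^3$, with the shift on $T$ acting as $s^3$.
\item \cite[Theorem~1.8, Corollary~1.9]{RSS3}. A model contained in $T$ is equivalent to some $T(\bd)$. An order contained in $A$ has DCC on ideals.
\item \cite{Ro,RSS4}. Let $U$ be elliptic of degree at least 4 and let $p\in E$. The blowup $U(p)$ is elliptic, and $U/U(p)\cong\bigoplus_{i\ge1}L[-i]$ for the \emph{exceptional line module} $L=U(p)/J$. A line module $L$ is saturated, has $H^1(L)=0$, and has $\Ext^i(L,U(p))=0$ for $i\ne1$. Moreover $U_1=\Hom(J,U(p))_1$.
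\item \cite[Theorem~1.5]{RSS5}, \cite[Corollary~1.10]{RSS6}. Neither $T$ nor a quadric has the form $U(p)$. Every quadric is birational to a Sklyanin algebra.
\item \cite[Theorem~1.8]{RSS6}. For general $p_1,p_2,p_3$ we have $T(p_1+p_2+p_3)=T'(p_1'+p_2'+p_3')$ with $T'\cong T$. The new exceptional lines come from the lines through two of the $p_i$.
\end{enumerate}
\end{theorem}

By part (2), an order in $D$ that contains an order of $A$ has a smallest nonzero ideal, which we call its \emph{heart}. Indeed, each of its nonzero ideals meets the smaller order, so contains the minimal ideal of that order.

\section{Preliminary results}\label{prelim}

The first lemma belongs to Artin's theory of prime divisors \cite{Ar}.

\begin{lemma}\label{val}
Every real valuation $w$ on $D$ that is trivial on $\kk$ is a nonnegative multiple of $\nu$. Hence $\nu$ is preserved by all automorphisms of $D$, and no $B(\bm)$ has quotient division ring $D$.
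\end{lemma}
\begin{proof}
Let $-c\le0$ be the minimum of $w$ on $A_1$. If $c=0$, the elements of positive value form a proper ideal of the simple ring $A$, so $w=0$. If $c>0$, then $\bigoplus\{x\in A_n:w(x)>-cn\}g^n$ is an ideal of $T$ of infinite codimension containing $g$. It therefore equals $gT$, and $w=c\nu$. For the last claim, the division ring of $B(\bm)$ has two inequivalent valuations, at $t=0$ and $t=\infty$.
\end{proof}

Let $\Sigma\subsetneq E$ be a $\tau$-stable set, possibly empty, and let $\Gamma(\Sigma,-)$ be the limit of sections over nonempty open sets containing $\Sigma$. For $B=B(\bm)$ put $B_\Sigma=\bigoplus_{n\in\Z}\Gamma(\Sigma,\MM_n)t^n$. If $M\in\gr B$ has sheaf $\FF$, then
\begin{equation}\label{loc}
M\otimes_BB_\Sigma=\textstyle\bigoplus_n\Gamma(\Sigma,\FF\otimes\MM_n),
\end{equation}
since both sides are right exact and agree on shifts of $B$. The right side is exact. Hence $B\to B_\Sigma$ is a flat epimorphism, on either side.

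\begin{notation}
Let $U$ be almost elliptic, with $\ovl U\doteq B(\bm)$, and let $M\in\gr U$. The cokernel minus the kernel of $g:M[-1]\to M$ gives a class in $K_0(E)$. Its rank is the rank of $M$, and we write $\det M\in\Pic E$ and $\deg M$ for its determinant and degree. Let $\chi(M)$ be the constant term of the Hilbert polynomial. For a homomorphism $\psi:\Pic E\to\QQ$ put
\[\lambda(M)=\psi(\det M)-\psi(\tau)\chi(M).\]
\end{notation}

These invariants are additive. The shift $[1]$ acts on sheaves as $\FF\mapsto\tau_*(\FF(\bm))$, so
\begin{equation}\label{shift}
\lambda(U[i])=i\psi(\bm)-\psi(\tau)\chi(U).
\end{equation}
For the same reason a $g$-torsion module has determinant in $\langle\tau,\bm\rangle$, and has $\lambda=0$ if its GK-dimension is at most one.

A \emph{curve} is a finitely generated torsion $U^\circ$-module. It has the form $M^\circ$ with $M$ being $g$-torsionfree, and then $M/gM$ gives a sheaf of finite length $\deg M$. The numbers $\deg M$ and $\lambda(M)$ depend only on $M^\circ$, as does the length of this sheaf on each $\tau$-orbit. We say that the curve \emph{lies over} the orbits where that length is positive. The curves of degree 0 are the finite dimensional modules, and on these $\lambda=-\psi(\tau)\dim$.

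Suppose that $U'\subseteq U$ are elliptic models with symbols $B(\bm-\bd)\subseteq B(\bm)$. Reducing mod $g$ shows that a curve over $U$ restricts to a curve over $U'$ with the same invariants. It also shows, with Proposition~\ref{models}(2), that any curve inside $U^\circ/U'^\circ$ lies over orbits that meet $\bd$.

\begin{lemma}\label{AJ}
Let $\ovl T=B(\bm_T)$. For $M\in\gr T$ we have
$\lambda(M)=\frac19\psi(\bm_T)\deg M-\psi(\tau)\operatorname{rank}M$.
\end{lemma}
\begin{proof}
This holds for the $T[i]$ by \eqref{shift}, and they span $K_0(\qgr T)\otimes\QQ$.
\end{proof}

\begin{lemma}\label{gamma}
Let $U$ be an almost elliptic model. The determinants of all finitely generated graded left and right $U$-modules lie in a finitely generated subgroup $\Gamma(U)$ of $\Pic E$ containing $\tau$.
\end{lemma}
\begin{proof}
Let $C$ be the ring generated by $A$ and $A'=U^\circ$, and let $V\ni1$ be a finite dimensional generating space. Each $V^{i+1}A'/V^iA'$ is a factor of a sum of copies of $VA'/A'$. So there are finitely many orbits over which all subquotient curves of $C/A'$ lie. Together with $\tau$ and $\bm$ they generate a finitely generated group $\Gamma_0$.

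Let $J\subset D^r$ be a finitely generated $A'$-module of rank $r$, and let $J_0$ be the $A$-module with the same generators. By Theorem~\ref{known}(1), $J_0^3\oplus A^s\cong A^{3r+s}$ for some $s$. Hence $J^3\oplus A'^s$ is isomorphic to a module $J'$ with $J'C=C^{3r+s}$. Put $F=A'^{3r+s}$. Both $(J'+F)/F$ and $(J'+F)/J'$ are subquotients of sums of copies of $C/A'$. So $3\det M\in\Gamma_0$ whenever $M^\circ\cong J$. Every module is the factor of a free module by such an $M$, and the left side is symmetric.
\end{proof}

\section{The growth of $R$}\label{growth}

\begin{notation}\label{setup}
Let $R$ be a cg noetherian domain with $Q=Q_{\gr}(R)=D[z^{\pm1};\alpha]$. Veronese rings of $R$ are noetherian and $R$ is finite over them, so we may pass to them freely.

By Lemma~\ref{val}, $\nu$ extends to the homogeneous elements of $Q$, with $\nu(z)$ arbitrary. Choose the extension so that the least value of $\nu(x)/\deg x$ on a finite generating set of $R$ is 0. After taking a Veronese ring, $\nu$ is integer valued, $\nu\ge0$ on $R$, and $z\in R_1$ has $\nu(z)=0$. Put
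\[I^j=\{x\in R:\nu(x)\ge j\},\qquad G^j=I^j/I^{j+1},\qquad\ovl R=G^0,\]
where the condition on $\nu$ applies to homogeneous components. Conjugation by $z$ acts on $K$ by an automorphism commuting with $\tau$, hence by a translation $\rho$.

Suppose that $|\rho|=\infty$ and $\ovl R\neq\kk[z]$. Then $D_{\gr}(\ovl R)$ is the function field of a curve $E'$ on which $\rho$ has no finite orbit, so $E\to E'$ is an isogeny. Theorem~\ref{curves} gives divisors $\bx$ and $\by\geq0$ on $E'$ with
\begin{equation}\label{Rbar}
\ovl R_n=H^0\bigl(E',\OO(\bx+\bx^\rho+\dots+\bx^{\rho^{n-1}}-\by)\bigr)z^n\quad\text{for }n\gg0.
\end{equation}
We identify $\bx$ and $\by$ with their pullbacks to $E$. In the remaining cases we put $\bx=0$.
\end{notation}

\begin{lemma}\label{uniform}
Let $\Lambda$ be a left noetherian algebra and $F$ a cyclic graded $(\Lambda,\ovl T)$-bimodule, generated in degree 0. There is a coherent sheaf $\FF$ of left $\Lambda\otimes\OO_E$-modules such that $F_m=H^0(\FF\otimes\MM_m)$ and $H^1(\FF\otimes\MM_m)=0$ for all $m\gg0$.
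\end{lemma}
\begin{proof}
A coherent $\Lambda\otimes\OO_E$-module is a factor of a finite sum of sheaves $\Lambda\otimes\OO(\bd)$. So its twists by line bundles of large degree have no $H^1$.

Write $F=(\Lambda\otimes\ovl T)/N$. The space $N_m$ generates a sheaf $\mathcal I_m\otimes\MM_m$. The left ideals $\mathcal I_m\subseteq\Lambda\otimes\OO_E$ increase, so they stabilise at some $\mathcal I=\mathcal I_l$. Apply the vanishing to the kernel of $N_l\otimes\OO_E\to\mathcal I\otimes\MM_l$. This gives $N_m=H^0(\mathcal I\otimes\MM_m)$ for $m\gg0$. Take $\FF=(\Lambda\otimes\OO_E)/\mathcal I$.
\end{proof}

\begin{theorem}\label{volume}
In Notation~\ref{setup}, $\deg\bx>0$ and $N\rho=e\tau$ for some $N,e\ge1$. Moreover
\[\dim R_n=\frac{e\deg\bx}{2N}\,n^2+O(n).\]
In particular $\GK R=3$.
\end{theorem}
\begin{proof}
Put $f(n)=\dim R_n$ and fix $\psi$ with $\psi(\tau)=1$. For each $n$, $P_n=\bigoplus_mR_nA_mg^m$ is a finitely generated torsionfree $T$-module of rank one. Apply Lemma~\ref{uniform} to the $(R,\ovl T)$-bimodule $\bigoplus_nP_n/gP_n$. We obtain $\FF=\bigoplus\FF_n$ and an integer $m_0$, independent of $n$, such that
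\[\dim R_nA_m=\tfrac92m(m+1)+m\deg\FF_n+\chi(P_n)\quad\text{for }m\ge m_0.\]
Choose a nonzero $b\in R_c$ with $A_{m_0+1}b\subseteq R$. For $m=m_0$ and $m=m_0+1$ the left side lies between $f(n)$ and $f(n+c)$. Writing $\Delta_n=1+f(n+c)-f(n)$, we get
\begin{equation}\label{est}
\deg\FF_n=O(\Delta_n),\qquad\chi(P_n)=f(n)+O(\Delta_n).
\end{equation}

Taking symbols maps $\FF_n$ onto the sheaf $\mathcal R_n\supseteq\OO_E$ generated by $z^{-n}\ovl R_n\subset K$. The kernels are torsion sheaves, and their direct sum is a coherent $R\otimes\OO_E$-module. So they are all supported on one finite set, and
\[\psi(\det\FF_n)=\psi(\mathcal R_n)+O(\deg\FF_n).\]
We have $\psi(\mathcal R_n)=\kappa n^2+O(n)$, where $\kappa=\frac12\psi(\rho)\deg\bx$. When $\bx\neq0$ this follows from \eqref{Rbar}. Otherwise the functions in $z^{-n}\ovl R_n$ have poles of order $O(n)$ in a fixed finite set. Now Lemma~\ref{AJ} and \eqref{est} show that $u(n)=f(n)-\kappa n^2$ satisfies
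\begin{equation}\label{ineq}
|u(n)|\le c_1\bigl(u(n+c)-u(n)\bigr)+c_2n
\end{equation}
for constants $c_1>1$ and $c_2$.

Suppose $u(n)>c_3n$ for one large $n$, with $c_3$ large. Then \eqref{ineq} gives $u(n+c)\ge(1+\frac1{2c_1})u(n)>c_3(n+c)$, so $f$ grows exponentially. This is impossible for a noetherian algebra \cite{SZ}. In the other direction \eqref{ineq} gives $u(n+c)\ge(1-\frac1{c_1})u(n)-c_2n$, so $u(n)\ge-c_4n$ by induction. Thus $f(n)=\kappa n^2+O(n)$.

If $\kappa=0$, then $D$ is commutative by \cite[Theorem~0.1]{AS}. So $\deg\bx>0$, and $\psi(\rho)>0$ for every $\psi$ with $\psi(\tau)=1$. This forces $\rho$ to be a positive rational multiple of $\tau$ in $E\otimes\QQ$.
\end{proof}

\section{Constructing a model}\label{model}

After another Veronese we have $\rho=e\tau$. Let $\GG$ be the group of symbols of nonzero homogeneous elements of $Q$. It is generated by $K^\times$, $z$ and $t$. An element $x$ acts on $K$ as $\tau^{m(x)}$, where $m(x)=e\deg x-\nu(x)$. Write $\bd^x$ for the corresponding pullback of a divisor.

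A \emph{divisor map} on a subgroup of $\GG$ containing $K^\times$ is a map $Z$ to divisors on $E$ with
\[Z|_{K^\times}=\dv,\qquad Z(xy)=Z(x)+Z(y)^x.\]
The \emph{base divisor} of a space of symbols of fixed degree and value is the minimum of $Z$ on it.

\begin{lemma}\label{Z}
There is a divisor map on $\GG$ with $Z(z)=\bx$. It satisfies $\deg Z(x)=d\,m(x)$, where $d=\deg\bx/e$ is an integer, and $Z\ge0$ on every $G^j$.
\end{lemma}
\begin{proof}
The condition $Z(z)=\bx$ defines a divisor map on $\GG_0=K^\times\langle z\rangle$. For $n\gg0$ the base divisor of $\ovl R_n$ is $\by$. Since $\ovl R_nb\subseteq\ovl R$, we have $Z(b)\ge0$ for all $b\in\ovl R$.

The group $\GG$ acts on the divisor maps of $\GG_0$ by $Z^x(y)=Z(x^{-1}yx)^x$. The divisor $\bw_x=Z^x(z)-\bx$ has degree 0. The $x$ for which it has degree 0 on every $\rho$-orbit form a subgroup containing $\GG_0$.

Let $0\ne x\in G^j$. As $R$ is noetherian, $G^j=\sum x_i\ovl R$ for finitely many $x_i$. For $b\in\ovl R_n$ we have $x^{-1}bx\in\sum(x^{-1}x_i)\ovl R$. So
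\[Z^x(b)=Z(b)+\bw_x+\bw_x^z+\dots+\bw_x^{z^{n-1}}\]
is effective outside a finite set independent of $b$ and $n$. Hence $\bw_x$ has nonnegative degree on each $\rho$-orbit, and so has degree 0 on each. The values of $\nu$ on $R$ generate $\Z$, so our subgroup is $\GG$.

Thus $\bw_t=\bm^z-\bm$ for some divisor $\bm$. This is exactly the condition for $Z(t)=\bm$ to extend $Z$ to $\GG=\GG_0\rtimes\langle t\rangle$. As $t^{-1}zt\in K^\times z$, the divisor $\bw_t$ is linearly equivalent to $\bx^\tau-\bx$. So $(\deg\bx)\tau=(\deg\bm)\rho$, which gives the degree formula.

Finally, the poles of $Z$ on $G^j=\sum x_i\ovl R$ lie in a finite set. Left multiplication by the spaces $\ovl R_n$ would move any pole to infinitely many points, so there are none.
\end{proof}

By Theorem~\ref{volume} and Riemann--Roch, for $0\leq k\le en$ we now have
\begin{equation}\label{counts}
\begin{gathered}
\dim R_n=h_d(en)+O(n),\qquad\dim I^k_n\le h_d(en-k),\\
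\dim R_n/I^k_n\le h_d(en)-h_d(en-k).
\end{gathered}
\end{equation}
For a divisor $\bv$, let $B^j(\bv)$ be the right $\ovl R$-module spanned by the symbols $x$ with $\nu(x)=j$ and $Z(x)\ge\bv$. Then $xB^j(\bv)=B^{j+\nu(x)}(Z(x)+\bv^x)$ and $B^j(\bv)+B^j(\bw)\doteq B^j(\min(\bv,\bw))$.

\begin{lemma}\label{levels}
There are $j_0\geq1$ and a divisor $\bv$ with the following properties.
\begin{enumerate}[(1)]
\item $G^j\doteq B^j(\bv)$ for all $j\ge j_0$.
\item For each $k\ge2j_0$ there are $s_1,\dots,s_4\in R$, of value $k$ and degree $O(k)$, such that $\sum\bar s_iG^j\doteq G^{k+j}$ for all $j\ge j_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). By \eqref{Rbar}, a finitely generated submodule of $B^j(0)$ is determined in high degrees by a coherent sheaf on $E'$. Lifts to $D$ of a basis of $K$ over $\kk(E')$ have a common denominator in $R$. So some $G^j$ has the same rank as $B^j(0)$, and hence this holds for all $j\ge j_1$, say.

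For such $j$, the sheaves of $G^j$ and $B^j(0)$ agree outside a finite set. Those of $\ovl R_nG^j$ and $B^j(\by)$ then agree outside a translate of that set. Using two large values of $n$, we find that $G^j\supseteq B^j(\by)$ in high degrees.

Let $\bv_j\ge0$ be the base divisor of $G^j_n$ for $n\gg0$. If $j,j'\ge j_1$, then in high degrees $G^{j+j'}$ contains $G^j_nB^{j'}(\by)$. Varying $n$ again, it contains $B^{j+j'}(\bv_j)$. Take $\bv=\bv_j$ of least degree, and $j_0=j+j_1+1$.

(2). Choose $c$ so that $\bv$ and $\tau^i\bv$ are disjoint for $|i|\ge c$. Choose $N_0$ so that $G^j_n$ has base divisor $\bv$, and $en-j\ge(e+1)c$, whenever $j_0\le j\le2j_0$ and $n\ge N_0$. Write $k=k_1+\dots+k_r$ with $r\geq2$ and $j_0\le k_i\le2j_0$.

For $n\ge kN_0+c$, the product $G^{k_1}_{N_0}\cdots G^{k_{r-1}}_{N_0}G^{k_r}_{n-(r-1)N_0}$ has base divisor $\bv$ plus $r-1$ translates of $\bv$. Moving $c$ units of degree from the last factor to the first replaces these translates by others disjoint from them. So $G^k_n$ has a subspace with base divisor $\bv$, and two general elements of it have the same base divisor. Do this for $n=kN_0+c$ and for $n=kN_0+2c$. The four elements obtained satisfy $\min_i(Z(s_i)+\bv^{s_i})=\bv$, and (1) finishes the proof.
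\end{proof}

\begin{prop}\label{big}
There is a $\Z$-graded ring $R\subseteq\cA\subseteq Q$ such that $\cA_{-1}\ne0$ and $\wt{\cA_0}$ is a model of degree $d$.
\end{prop}
\begin{proof}
Let $Q^{\ge l}$ be spanned by the homogeneous elements of value at least $l$. Let $R'$ be spanned by the homogeneous $y$ such that, for every $l$, we have $yR_n\subseteq R+Q^{\ge l}$ for $n\gg0$. Put
\[\cA=\{x\in Q:xI^k\subseteq R'\text{ for some }k\}.\]
This is a ring. Indeed, suppose $xI^k\subseteq R'$ and $x'\in\cA$. If $w\in R$ has large value and $l\geq k$, then $x'wR_n\subseteq I^k+Q^{\ge l}$ for $n\gg0$, so $xx'w\in R'$.

By Lemma~\ref{levels}(1), each homogeneous $x\in\cA$ has $Z(x)+\bv^x\ge\bv$. Therefore $\gr\cA_0\subseteq B(\bm-\bv+\bv^\tau)$, a ring of degree $d$. It remains to produce enough elements.

Take $s_1,\dots,s_4$ as in Lemma~\ref{levels}(2). Induction on $l$ shows that, for $w\in I^{k+j_0}$, we have $wR_n\subseteq\sum s_iR+I^l$ when $n\gg0$. Hence
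\begin{equation}\label{test}
xs_i\in R\text{ for }i=1,\dots,4\quad\Longrightarrow\quad x\in\cA.
\end{equation}
By \eqref{counts}, for large $n$ there is a nonzero $a\in R_n$ with $m(a)=O(\sqrt n)$. Take $k=\nu(a)$, and let $n_i=\deg s_i=O(n)$. Consider
\[R_n\longrightarrow\textstyle\bigoplus_iI^k_{n+n_i}/aR_{n_i},\qquad b\mapsto(bs_i).\]
By \eqref{counts}, the $i$th summand has dimension at most $h_d(en_i+m(a))-\dim R_{n_i}=O(n^{3/2})$. So the kernel $V_n$ has codimension $O(n^{3/2})$, and $a^{-1}V_n\subseteq\cA_0$ by \eqref{test}. The same count with $b\in R_{n-1}$ gives $\cA_{-1}\ne0$.

Given nonzero $r,r'\in R_c$, for large $n$ there is a nonzero $u\in R_{n-c}$ with $ur,ur'\in V_n$. Then $r^{-1}r'=(a^{-1}ur)^{-1}(a^{-1}ur')$. The ring $\cA_0$ is noetherian by Theorem~\ref{curves}(3), so it is an order in $D$. Finally $\nu\ge-en$ on $a^{-1}V_n$, so the degree is exactly $d$.
\end{proof}

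\section{From models to elliptic algebras}\label{ell}

\begin{prop}\label{almost}
Every model $U$ is equivalent to an almost elliptic model.
\end{prop}
\begin{proof}
Write $\ovl U$ as in Theorem~\ref{curves}(1), with $d=\deg\bm$. Its saturation as a right module is $B'=B(\bm-\by+\by^\tau)$, and $H^1(\ovl U[n])=0$ for $n\ge1$. For $l\ge1$ set
\[V^l=\textstyle\bigoplus_n\Hom_{\qgr U}(U/g^l,U/g^l[n]),\qquad C^l=V^l/(U/g^l).\]
Then $V^l$ is a ring and $C^l$ is a $U$-bimodule.

In degrees at least some $n_0$, the ring $\ovl U$ agrees with the left ideal of $B'$ cut out by $\by$. So there the left module $C^1=B'/\ovl U$ has no finite dimensional submodules and corresponds to a sheaf of finite length. As $|\tau|=\infty$, the number $c=\sum_i\dim\Hom(C^1,C^1[i])$, computed in $\qgr$ for left modules, is finite.

In degrees $n\ge l+n_0$, the vanishing of $H^1$ gives $g^iC^l/g^{i+1}C^l\cong C^1[-i]$ for $i<l$. A left module map $C^l\to C^l[n]$ with image in $g^iC^l$ induces a map $C^1\to C^1[n-i]$. This vanishes only if the image lies in $g^{i+1}C^l$. So such maps form, in $\qgr$, a space of dimension at most $c$.

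Apply this to right multiplications. The ideal $\{s\in U:C^l_{\geq l+n_0}s=0\}$ has codimension at most $c$ in every degree. These ideals decrease with $l$, so the same bound holds for their intersection $J$.

Fix generators $s_i$ of the right ideal $J$, with $\bar s_1\ne0$, and finitely many defining relations $\sum s_ir_i=0$. Let $n=l+n_0$ and $x\in V^l_n$. Then $xs_i\in U/g^l$, and we choose lifts $w_i\in U$ linearly in $x$. For each relation, $\sum w_ir_i$ lies in a graded piece of $g^lU$ whose dimension is bounded independently of $l$. So boundedly many linear conditions on $x$ ensure that $w_i\in J$ and that $s_i\mapsto w_i$ is an endomorphism of $J$. This endomorphism is nonzero if $x\ne0$.

Thus $\dim(\End J)_n\ge\dim V^l_n-O(1)=h_d(n)-O(1)$. The model $\End\wh J$ has symbols in $B'$, so it is almost elliptic.
\end{proof}

Call an almost elliptic model $U$ \emph{optimal} if its defect $\delta$ is least in its equivalence class. Call submodules of $D[g^{\pm1}]$ \emph{close} if their sum modulo their intersection has GK-dimension at most one. If $U$ is optimal, then
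\begin{equation}\label{hull}
\text{every finitely generated module close to $U$ is contained in $U$.}
\end{equation}
Indeed the sum of these modules is a $g$-divisible ring whose symbols lie in the saturation $B(\bm)$ of $\ovl U$. It is thus an equivalent almost elliptic model containing $U$.

By \cite[Theorem~E4.3]{AZ2}, the graded right ideals of $U$ with a given Hilbert function form a projective scheme, which we call a Hilbert scheme of $U$.

\begin{lemma}\label{rigid}
Let $U$ be optimal, of degree $d$ and defect $\delta$. Let $Y$ be an irreducible closed subset of a Hilbert scheme of $U$. Suppose that each $J\in Y$ has $\dim(\End J)_n\ge h_d(n)-\delta$ for $n\gg0$. Then for any $J_0,J_1\in Y$ there is $y\in D$ such that $yJ_0$ is close to $J_1$.
\end{lemma}
\begin{proof}
\emph{Step 1: each $J/gJ$ gives a line bundle on $E$.} Dividing by a power of $g$, assume $J\not\subseteq gU$. By optimality, $U'=\End\wh J$ is almost elliptic and $U'\doteq\End J$. So the nonzero module $\ovl J\subseteq\wh J/g\wh J$ is stable under left multiplication by $\ovl{U'}_n$ for $n\gg0$. Its sheaf is therefore the whole sheaf of $\wh J/g\wh J$. Thus the $g$-torsion module $\wh J/J$ is finite dimensional mod $g$, and hence finite dimensional.

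\emph{Step 2: the family is formally constant.} Choose a smooth connected projective curve $C\to Y$ with points $c_0,c_1$ over $J_0,J_1$, and let $\JJ\subseteq U\otimes\OO_C$ be the family. The module $\JJ/g\JJ$ is flat over $C$, so by Step 1 it gives a line bundle on $E\times C$. The resulting morphism $C\to\Pic E$ lands in the finitely generated group $\Gamma(U)$, so it is constant. After twisting $\JJ$ by a line bundle on $C$, we obtain an isomorphism $\varphi_1$ from $(J_0/gJ_0)\otimes\OO_C$ to $\JJ/g\JJ$ in high degrees. We normalise it to be the identity at $c_0$.

Suppose $\varphi_1$ lifts to a family of maps $\varphi_l:J_0\to\JJ/g^l\JJ$ in $\qgr$ that is the projection at $c_0$. The obstruction to lifting it once more, locally on $C$, is a section of the trivial bundle with fibre $\Ext^1_{\qgr}(J_0,(J_0/gJ_0)[-l])$. This section vanishes at $c_0$, hence everywhere. Local lifts are unique, since $\Hom_{\qgr}(J_0,(J_0/gJ_0)[-l])=0$. So they glue to $\varphi_{l+1}$.

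\emph{Step 3.} At $c_1$ we get an injective $U$-linear map $\varphi$ from $J_0$ to
\[P=\textstyle\bigoplus_n\varprojlim_lH^0\bigl((J_1/g^lJ_1)[n]\bigr)\supseteq J_1.\]
Here $\dim P_n\le\sum_{i\le n}\dim H^0((J_1/gJ_1)[i])=\dim(J_1)_n+O(1)$. So $\varphi^{-1}(J_1)$ is close to $J_0$, and on it $\varphi$ is multiplication by some $y\in D$. As $J_0$ and $J_1$ have the same Hilbert function, $yJ_0$ is close to $J_1$.
\end{proof}

\begin{theorem}\label{elliptic}
Every model is equivalent to an elliptic model.
\end{theorem}
\begin{proof}
By Proposition~\ref{almost} we may take $U$ optimal, and we must show that $\delta=0$. Choose $m\gg0$ and $a\in U_m\setminus gU$. Put $M=U/aU$ and $J_0=(aU)_{\ge N}$ with $N\gg m$.

The Hilbert scheme has tangent space $\Hom(J_0,M)_0$ at $J_0$, with obstructions in $\Ext^1(J_0,M)_0$. By $\chi$, these spaces are $H^0(M[m])$ and $H^1(M[m])$. Since $M/gM$ gives a sheaf of finite length, $\dim H^0(M[n])-\dim H^1(M[n])$ equals the Hilbert polynomial of $M$ for every $n$. So some component $Y$ through $J_0$ has
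\[\dim Y\ge h_d(m)-h_d(0)=\dim U_m-1+\delta.\]

Again by $\chi$, $\Ext^1(J_0,J_0)_n=0$ for $n\gg0$. For such $n$, $\dim(\End J)_n$ is constant near $J_0$, and it is upper semicontinuous on $Y$. So Lemma~\ref{rigid} applies, and each $J\in Y$ is close to some $a'U$ with $\deg a'=m$. By \eqref{hull}, $J\subseteq a'U\subseteq U$, and so $J=(a'U)_{\ge N}$. Hence $\dim Y\le\dim U_m-1$.
\end{proof}

\section{Classifying elliptic models}\label{class}

Fix $B=B(\bm)$ of degree $d$. An elliptic algebra $U$ with $U/gU=B$ is the Rees ring of a filtered deformation of $B$. If $U$ is birational to a Sklyanin algebra, this deformation is nontrivial by Lemma~\ref{val}. The statements of this section can be checked after extending $\kk$, so we take $\kk$ uncountable.

\subsection{Degree at most three}

\begin{lemma}\label{HH}
$B$ has no derivations of negative degree. If $d\le3$, then $\dim\HH^2(B)_{<0}\le10-d$.
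\end{lemma}
\begin{proof}
Let $\Sigma$ be empty or a single orbit, and let $X$ be $B_\emptyset$ or $B_\emptyset/B_\Sigma$ respectively. By \eqref{loc}, $\HH^*(B,X)=\HH^*(B_\Sigma,X)$. The ring $B_\Sigma$ is strongly graded, so the part of degree $-j$ is computed from $\HH^*(O,X_{-j})$, where $O=(B_\Sigma)_0$. That cohomology is killed by all $f-f^{\tau^j}$ with $f\in O$, and for $j\neq0$ these generate the unit ideal. Now use the exact sequence of bimodules
\[0\to B\to B_\emptyset\to\textstyle\bigoplus_{\text{orbits }\Sigma}B_\emptyset/B_\Sigma\to\bigoplus_nH^1(\MM_n)\to0.\]
Its last term is the graded dual of $B$, by Serre duality with a translation invariant differential. For $j>0$ we get
\[\HH^1(B)_{-j}=0,\qquad\HH^2(B)_{-j}=(B_j/[B,B]_j)^*.\]

Let $\eta_j$ be the dimension of the last space. The centraliser of a nonzero $x\in B_1$ is $\kk[x]$. Also, a class in $\HH^2(B)_{-j}$ is determined by adding to each defining relation $r$ an element of $B_{\deg r-j}$.

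If $d=3$, every element of $\bigwedge^2B_1$ is decomposable, so $\eta_1=\eta_2=3$. There are three quadratic relations and one cubic \cite{ATV1}, so $\eta_3\le1$ and $\eta_j=0$ for $j>3$.

If $d=2$, then $\eta_1=2$ and $\eta_2=3$. Here $B=\Lambda/(\Omega)$, where $\Lambda$ has two cubic relations and $\Omega$ is normal of degree 4 \cite{ATV1}. So $\eta_4\le1$ and $\eta_j=0$ for $j>4$. A first order deformation that only adds $x\in B_1$ to $\Omega$ would make $x$ normal in $B$, which forces $x=0$. Hence $\eta_3\le2$.

If $d=1$, then $B$ has generators $x,y$ of degrees 1 and 2. Comparing poles shows that the words with at most one $y$ form a basis. Commutators with $x$ give $\eta_1=1$ and $\eta_2,\eta_3,\eta_4\le2$. The module $H$ of right syzygies of $(x,y)$ comes from a line bundle of degree $-3$. So $H_{n-1}x$ has codimension one in $H_n$ for $n\ge4$. For $n\ge7$ the system $H_{n-2}$ has no base points, so $H_n=H_{n-1}x+H_{n-2}y$. Thus there is at most one relation in each of the degrees 4, 5, 6, and there are no others. Hence $\eta_6\le1$ and $\eta_j=0$ for $j>6$.

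It remains to show $\eta_5\le1$. The first two relations rewrite $y^2$ and $yxy$. Let $\Lambda$ be the algebra they define, and write $B=\Lambda/\mathfrak i$ with $\mathfrak i=(\Omega)$. Modulo $x\mathfrak i_7+\mathfrak i_7x$, the space $\Lambda_8$ is spanned by $yx^4y$ and the basis words. So some nontrivial combination of $y\Omega$ and $\Omega y$ lies in $x\mathfrak i_7+\mathfrak i_7x$. A deformation that only adds $x$ to $\Omega$ would then make $yx,xy,x^3$ dependent in $B$, which they are not.
\end{proof}

By \cite[Proposition~2.3]{Ra2} and its proof, the absence of negative derivations means that the filtered deformations of $B$ form the spectrum of a positively graded algebra. Its tangent space at the origin is $\HH^2(B)_{<0}$. So the nontrivial deformations, up to rescaling $g$, form a closed subscheme $\mathcal P_d$ of a weighted projective space of dimension $\dim\HH^2(B)_{<0}-1$.

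Let $2\le d\le9$ and $r=9-d$. Let $X_d$ be the variety of $r$-tuples $(p_i)\in E^r$ together with a translation carrying the class of $\bm_T-\sum p_i$ to that of $\bm$. It is a finite cover of $E^r$, irreducible if $r\geq1$. The algebras $T(\sum p_i)$ have constant Hilbert series, so they define a morphism $X_d\to\mathcal P_d$ with closed image. Similarly the quadrics form a closed subset of $\mathcal P_8$.

For $d=1$, let $X_1$ be the closure of the graph of the rational map that also records $T(\bd)_2$ in the Grassmannian of $T_2$. We check that each flat limit $U\subseteq T$ of the generic $T(\bd)$ is an elliptic model.

Such a limit lies in $U'=T(p_1+\dots+p_7)$, has $U_1=\kk g+\kk x$, and has $\ovl U\subseteq B(\bm_T-\bd)$. Suppose that $\ovl U_2=\kk\bar x^2$. Then $U_2\supseteq gU_1'$, so $U_4$ contains $x^4$, the space $g(x^2U_1'+xU_1'x+U_1'x^2)$, and $g^2U_2'$. Translates of a nonconstant function are independent modulo constants, so $\dim U_4\ge1+4+7>h_1(4)$. This is absurd. Hence $\ovl U=B(\bm_T-\bd)$, and the Hilbert series shows that $U$ is $g$-divisible and generated in degrees 1 and 2. By semicontinuity $T_1U$ has rank one over $U$, so $U$ is a model. We thus have a morphism $X_1\to\mathcal P_1$ as well.

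\begin{prop}\label{low}
The image of $X_d$ has dimension $9-d$. If $d\le3$, it is all of $\mathcal P_d$.
\end{prop}
\begin{proof}
Suppose the $p_i$ lie on distinct orbits. Then $T(\bd-p_i)^\circ/T(\bd)^\circ$ contains a curve of positive degree lying over the orbit of $p_i$. So a multiple of $p_i$ lies in $\Gamma(T(\bd))$. This group is countable, so a very general fibre of $X_d\to\mathcal P_d$ is finite. The second claim now follows from Lemma~\ref{HH}.
\end{proof}

Applying this to five point blowups of quadrics shows that every quadric is birational to our fixed algebra $S$.

\subsection{Higher degree}

\begin{lemma}\label{lines}
Let $\bd=p_1+\dots+p_r$, where $1\leq r\le6$ and the $p_i$ are algebraically independent over a field of definition of $T$. Let $L$ be a line module over $T(\bd)$.
\begin{enumerate}[(1)]
\item If $r\ne2$, then $L$ is an exceptional line for some presentation of $T(\bd)$ as a blowup of a copy of $T$.
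\item If $r=2$, there is at most one line module other than the two exceptional ones.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in $(\Pic E\otimes\QQ)/\QQ\tau$, where $\ell=\bm_T/3$ and the $p_i$ are independent. By Lemma~\ref{AJ}, a curve over $T$ has class $a\ell$, and $a$ is an integer because $\qgr T=\qgr S$. So no nonzero curve over $T$ lies only over the orbits of the $p_i$.

Put $A'=T(\bd)^\circ$, and let $L_i$ be the exceptional line of $T(\bd)\subset T(\bd-p_i)$. Reducing mod $g$ shows that $A/A'$ is a direct sum of infinitely many copies of each $L_i^\circ$, and similarly on the left. For a curve $M$ over $A'$ we have the exact sequence
\[0\to\Tor_1(M,A)\to\Tor_1(M,A/A')\to M\to M\otimes A\to M\otimes(A/A')\to0.\]
The two terms involving $A/A'$ are subquotients of sums of the $L_i^\circ$. If $M$ is finite dimensional, the two $A$-modules therefore vanish. Then $M\cong\Tor_1(M,A/A')$, which is zero or infinite dimensional, so $M=0$. Thus curves of degree one are simple.

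Let $M$ have degree one. By the sequence, its class is $a\ell-\sum m_ip_i$, where $3a=\deg(M\otimes A)$ and the integers $m_i$ have sum $3a-1$. If $a=0$, then $M\cong L_i^\circ$ for some $i$.

Suppose $a\ge1$ and $r\ge3$, and order the $m_i$ decreasingly. As $r\le6$, we have $m_1+m_2+m_3\ge(3a-1)/2$, which exceeds $a$ when $a\ge2$. When $a=1$ integrality gives $m_1+m_2+m_3\geq2$. In the Cremona transformation of Theorem~\ref{known}(5) we have $p_1'=\ell-p_2-p_3$ and its permutations, so $\ell'=2\ell-p_1-p_2-p_3$. The coefficient of $\ell'$ in the class of $M$ is $2a-m_1-m_2-m_3<a$. The new points are again generic, so by induction $M$ becomes exceptional.

If $r\le2$ and $a\geq1$, add generic points until there are three, and restrict $M$. The new coefficient is $1-a\geq0$. So $M$ restricts to one of the three new exceptional curves. Comparing classes, $r=2$ and this is the curve $M'$ of class $\ell-p_1-p_2$. Then $M$ is a factor of $M'\otimes A'$. That curve has length one on the orbit in question, so $M$ is unique.

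Finally, $L^\circ$ determines $L$. An isomorphism $L^\circ\cong L'^\circ$ gives an embedding $L\to L'[i]$ that is nonzero mod $g$. Its cokernel is finite dimensional, so $i=0$ and $L\cong L'$.
\end{proof}

\begin{theorem}\label{standard}
Every elliptic model is isomorphic to a quadric or to an elliptic model contained in $T$.
\end{theorem}
\begin{proof}
We show by induction on $d$ that an elliptic model $U$ is a quadric or comes from $X_d$. By Proposition~\ref{low} we may take $d\ge4$. Choose $p\in E$ with no nonzero multiple in $\Gamma(U)$. Put $U'=U(p)$, with exceptional line $L=U'/J$. By induction and Theorem~\ref{known}(4), $U'\cong T(\bd)$ with $r=\deg\bd\geq1$. In particular $d\le9$.

\emph{Step 1: $L$ deforms with $U'$.} Let $X=\Ext^2_{U'}(L,U)$, a finitely generated left $U$-module. Then $X/gX$ embeds in $\Ext^2_{\ovl{U'}}(L/gL,\ovl U)$. By \eqref{loc}, this vanishes after localising away from the orbit of $p$. So $X^\circ$ is a curve over that orbit, and it is finite dimensional by the choice of $p$. Now $X$ maps onto $\bigoplus_{i\geq1}\Ext^2_{U'}(L,L)[-i]$, so $\Ext^2_{U'}(L,L)$ is $g$-torsion.

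For $n\ge1$ we have $\Ext^1_{\qgr}(L,(L/gL)[n])=0$, as it is an Ext group between distinct points of $E$. So $g$ embeds $\Ext^2_{\qgr}(L,L[n-1])$ in $\Ext^2_{\qgr}(L,L[n])$. For large $n$ these groups agree with the graded Ext groups, and hence $\Ext^2_{\qgr}(L,L)=0$. Since $L$ is saturated and $H^1(L)=0$, this gives $\Ext^1_{U'}(J,L)_0=0$. Thus $J$ lifts flatly along every deformation of $U'$.

Choose a $\kk[[s]]$-point of $X_{d-1}$ through $U'$ with Zariski dense image. Let $\mathcal U'$ be the resulting family and $\JJ$ a lift of $J$.

\emph{Step 2: the generic line is exceptional.} We claim that the geometric generic fibre of $\mathcal U'/\JJ$ is the exceptional line for a blowup of an algebra $U_\eta$ which is a quadric or comes from $X_d$. For $r\ne2$ this is Lemma~\ref{lines}(1).

For $r=2$, consider the two parameter family of blowups of quadrics at a point $q$. By \cite{LS}, a quadric carries curves of degree two whose determinant, modulo $\tau$, determines $\Omega$ up to countably many choices. This class and a multiple of $q$ lie in the group $\Gamma$ of the blowup. As in Proposition~\ref{low}, the family has a two dimensional image in $\mathcal P_7$. By induction that image lies in the image of $X_7$, and so is dense in it. The generic $T(p_1+p_2)$ is therefore a blowup of a quadric. The exceptional line of this blowup differs from the other two, by Theorem~\ref{known}(3)(4). The claim follows from Lemma~\ref{lines}(2).

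\emph{Step 3.} The $\kk[[s]]$-module $V=\Hom(\JJ,\mathcal U')_1$ has generic fibre $(U_\eta)_1$. Its reduction embeds in $\Hom(J,U')_1=U_1$, so equals $U_1$. Localise $\mathcal U'$ at the homogeneous elements outside $s\,\mathcal U'$, and let $\mathcal U$ be the subalgebra generated by $V$. It is flat with generic fibre $U_\eta$, and its special fibre maps onto $U$. The Hilbert series agree, so that fibre is $U$. After a translation of $E$ making the symbol ring constant, $U$ is a limit of $U_\eta$ in $\mathcal P_d$. The quadrics and the image of $X_d$ form closed sets, so $U$ lies in one of them.
\end{proof}

\section{The main classification}\label{final}

\subsection{The central element}

\begin{lemma}\label{bound}
Let $U$ be an elliptic model and let $\psi(\tau)=1$. Then $\lambda(M)=O(\deg M)$, as $M$ ranges over the curves without nonzero finite dimensional submodules.
\end{lemma}
\begin{proof}
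By Theorem~\ref{standard}, $U$ or a one point blowup of it is isomorphic to an elliptic model $U'\subseteq T$. Put $A'=U'^\circ$, and fix a nonscalar $a$ in its heart $\mathfrak h$. Then $a$ kills all finite dimensional $A'$-modules.

Let $M$ be a curve over $U$, $U'$ or $T$ without finite dimensional submodules. By saturating, we can write $M=N^\circ$ where $N/gN$ has no finite dimensional submodules. Then $N/gN$ is filtered by $\deg M$ modules $P$, each contained in some $\bigoplus_{n\in\Z}H^0(\OO_q\otimes\MM_n)$. Such a $P$ is one dimensional in every degree from its lowest onwards, with at most one exception. The symbol $\bar a$ has a fixed number of zeros, so its kernel and cokernel on $P$ have bounded dimension. In particular $P$ has boundedly many generators over $\ovl{U'}$, each killed by a nonzero element of $\ovl{U'}_2$. It follows that:
\begin{enumerate}[(a)]
\item the kernel and cokernel of $a$ on $M$ have dimension $O(\deg M)$;
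\item $\deg(M\otimes_{A'}A)=O(\deg M)$.
\end{enumerate}
We also claim:
\begin{enumerate}[(c)]
\item[(c)] over $A'$, the module $M$ has finite length, and its finite dimensional composition factors have total dimension $O(\deg M)$.
\end{enumerate}
Its largest finite dimensional $A'$-submodule is killed by $a$, so we may factor it out, by (a). Take a submodule $M_1$ of least positive degree such that $M/M_1$ has no finite dimensional submodules. Then $M_1\mathfrak h$ is simple, and $\dim M_1/M_1\mathfrak h=O(\deg M_1)$ by (a). Repeating with $M/M_1$ proves (c).

The $A$-module $M'=M\otimes_{A'}A$ has $\lambda(M')=O(\deg M)$, by Lemma~\ref{AJ} and (b). The kernel and cokernel of $M\to M'$ are subquotients of sums of copies of $A/A'$. As in Lemma~\ref{gamma}, their composition factors are among the finitely many composition factors of $A_1A'/A'$. By (b) and (c) there are $O(\deg M)$ of them.
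\end{proof}

\begin{theorem}\label{centre}
Let $U$ be an elliptic model. Let $\alpha$ be an automorphism of $D$ acting trivially on $K$, such that $\alpha(U^\circ)$ is equivalent to $U^\circ$. Then $Q=D[z^{\pm1};\alpha]$ has a central element of positive degree.
\end{theorem}
\begin{proof}
Write $\ovl U=B=B(\bm)$ and $d=\deg\bm$. Put $\nu(z)=0$, and write $z^{-1}tz=ft$ with $f\in K$.

By hypothesis each $Q_n$ contains a nonzero $U^\circ$-bimodule $W$ that is finitely generated on the right. Let $\OO(\bq_n)$ be the sheaf of $z^{-n}\gr W$. By Theorem~\ref{curves}(2),
\[B(\bm-n\dv f)=z^{-n}Bz^n\subseteq B(\bm+\bq_n-\bq_n^\tau).\]
So $\bq_n-\bq_n^\tau=-n\dv f$. Hence $\bq_n=n\bq_1$, whatever the choice of $W$, and $\deg\bq_1=0$.

This bounds $\gr W$, so there is a largest such bimodule $W_n$. We have
\begin{equation}\label{W0}
W_0=U^\circ,
\end{equation}
and also $W_{-n}W_n\subseteq U^\circ$ and $\End(W_n)=U^\circ$. No right submodule of $Q_n$ properly contains $W_n$ with finite codimension, because the sum of all such modules is a bimodule with the same bound on its symbols.

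Let $\delta_n$ be the codimension of $\gr W_n$ in its saturation. Let $b_n\in\wt W_n$ be a nonzero element of least degree $\mu_n\geq0$, so that $\delta_n\ge\mu_n(\mu_n-1)/2$. The curve $(\wt W_n/b_nU)^\circ$ has degree $d\mu_n$ and no finite dimensional submodules. Lemma~\ref{bound} and \eqref{shift} give
\[n\psi(\bq_1)+\delta_n=\lambda(\wt W_n)+O(1)=O(\mu_n+1)=O(\sqrt{\delta_n}+1)\quad\text{for all }n\in\Z.\]
So $n\psi(\bq_1)$ is bounded above, which forces $\psi(\bq_1)=0$. Then $\delta_n$ and $\mu_n$ are bounded.

The right ideals $J_n=b_{-n}\wt W_n$ thus have finitely many Hilbert functions. So there is an irreducible closed subset $Y$ of a Hilbert scheme that contains $J_n$ for infinitely many $n$, and in which these points are dense. As $\End J_n\cong U$, semicontinuity gives the hypothesis of Lemma~\ref{rigid}. By the maximality of the $W_n$, that lemma yields $uW_n=W_{n'}$ for some $n<n'$ and $u\in Q_{n'-n}$. Hence $uU^\circ u^{-1}=U^\circ$.

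Conjugation by $u$ acts on $K$ as a power of $\tau$ and preserves $B$. So it fixes $K$ and acts on each $B_i$ by $c^i$, for some $c\in\kk^\times$. If $c$ were not a root of unity, its eigenspaces would give $U^\circ\cong B$, contrary to Lemma~\ref{val}. So a power $\zeta$ of $u$ acts trivially on $B$. It then acts trivially on $U^\circ$, since otherwise the leading term of its action would be a derivation of negative degree.

Thus $\zeta$ centralises $D$. The centre of $D$ is $\kk$, as one sees from symbols. So $z\zeta z^{-1}=c'\zeta$ for a scalar $c'$, and $c'^{\deg\zeta}=1$. A power of $\zeta$ is central.
\end{proof}

\subsection{Noetherian algebras and maximal orders}

\begin{theorem}\label{main}
Let $R$ be a cg noetherian domain birational to $S$. Then $\GK R=3$, and some $R^{(n)}$ is isomorphic to an order equivalent to $U^{(e)}$, where $U$ is a blowup $T(\bd)$ or a quadric.
\end{theorem}
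\begin{proof}
The first claim is Theorem~\ref{volume}. Take $\cA$ from Proposition~\ref{big}. By Theorem~\ref{elliptic}, $\cA_0$ is equivalent to $U^\circ$ for an elliptic model $U$ of degree $d$. By Theorems~\ref{standard} and~\ref{known}(2), we may choose $U$ isomorphic to a blowup or a quadric.

For $0\neq w\in\cA_{-1}$ we have $z\cA_0w+w\cA_0z\subseteq\cA_0$. So conjugation by any nonzero element of $Q_1$ preserves the equivalence class of $U^\circ$. An element with symbol $zt^{-e}$ acts trivially on $K$, so Theorem~\ref{centre} gives a central $\zeta\in Q$ of positive degree. After a final Veronese, $\zeta\in Q_1$. Then $m(\zeta)=0$, so $\nu(\zeta)=e$. Setting $\zeta=g^e$ embeds $R$ in $\wt D$, in degrees divisible by $e$. Put $C=R[g]$.

\emph{Step 1: $\wh C$ is equivalent to $U$.} The ring $H=\sum_n\cA_n\zeta^{-n}$ contains $\cA_0$ and $C^\circ$. Choose inside $D$ a $(U^\circ,\cA_0)$-bimodule $P$ and an $(\cA_0,U^\circ)$-bimodule $P'$, both nonzero and finitely generated on the right. Each $\cA_n$ is finitely generated over $\cA_0$, so \eqref{W0} gives $PHP'\subseteq U^\circ$. Thus $H$ is equivalent to $U^\circ$ and lies in $\End(HP')$. So $\wh C\subseteq\wt H$ are models, and $\wt H$ has degree $d$.

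By \eqref{counts}, $\wh C$ also has degree $d$. Theorem~\ref{curves}(1) attaches a divisor to each of the two symbol rings. The inclusion between the rings bounds the degree of the first divisor by that of the second on every orbit, so these degrees agree. The divisors therefore differ by some $\bq-\bq^\tau$, and the symbol rings are equivalent. Now apply Proposition~\ref{models}(3).

The next two steps are the arguments of \cite[Propositions~8.7 and~8.10]{RSS3}.

\emph{Step 2: $g^r\wh C\subseteq C$ for some $r$.} Let $M^i=\{x\in\wh C:g^ix\in C\}$. The images $\ovl{M^i}$ are $\ovl R$-bimodules, so they stabilise by Theorem~\ref{curves}(3). Thus $\wh C=M^r+g\wh C$ for some $r$, and $\wh C=M^r$ by induction on degree.

\emph{Step 3: $C$ is a finite $R$-module.} By Step 1, $C^\circ$ contains an order of a copy of $A$. So it has a heart, which has finite codimension. Hence the ideals $(CR_{\ge n})^\circ$ stabilise, say from $n_0$ on. Each $C/CR_{\ge n}$ is a finite $\kk[g]$-module, so its $g$-torsion is finite dimensional. Therefore $CR_{\ge n}\doteq CR_{\ge n_0}$ for $n\geq n_0$. By the graded Nakayama lemma, $CR_{\ge n_0}$ is a finite $R$-module on each side. As $C$ embeds in this ideal and $R$ is noetherian, the same is true of $C$.

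So $R$, $C^{(e)}$, $\wh C^{(e)}$ and $U^{(e)}$ are all equivalent.
\end{proof}

\begin{cor}\label{max}
Let $R$ be a cg noetherian domain which is a maximal order and is birational to $S$. Then $R$ has a central element of positive degree, and $R^{(n)}\cong\End_U(P)^{(e)}$, with $n,e,U$ as in Theorem~\ref{main} and $P$ graded reflexive of rank one.
\end{cor}
\begin{proof}
The proof of Theorem~\ref{main} applies to some $R^{(n)}$. As at the end of the proof of Theorem~\ref{centre}, we may enlarge $n$ so that $\zeta$ is central in $Q_{\gr}(R)$. By Step 3, $R[\zeta]$ is finite over $R$, so $\zeta\in R$.

Put $\Lambda=R[\zeta^{-1}]$, which is again a maximal order. Its homogeneous elements with $\nu\ge0$ span a domain with noetherian Veronese ring $\wh C^{(e)}$. This domain is finite over $\wh C^{(e)}$, hence over $R$ by Step 2, and so it equals $R$. Thus $R^{(n)}=\wh C^{(e)}$.

We show that $C^\circ=\Lambda_0$ is a maximal order. Let $\mathfrak h$ be its heart and put $\mathfrak H=\Lambda\mathfrak h\Lambda$, so that $\mathfrak H^2=\mathfrak H$. Suppose $x\mathfrak a\subseteq\mathfrak a$, with $x\in D$ and $\mathfrak a$ a nonzero ideal of $C^\circ$. The bimodule $\Lambda/\mathfrak a\Lambda$ is torsion on the right and finitely generated on the left over $C^\circ[\zeta^{\pm1}]$. Its right annihilator is therefore a nonzero graded ideal, and so $\mathfrak H\subseteq\mathfrak a\Lambda$. Then $x\mathfrak H=x\mathfrak H^2\subseteq\mathfrak H$, which gives $x\in\Lambda_0$. With the symmetric statement, this proves maximality by \cite[Proposition~5.1.4]{MR}.

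Finally, choose a nonzero $(C^\circ,U^\circ)$-bimodule in $D$ that is finitely generated on the right, and let $P^\circ$ be its double dual over $U^\circ$. Maximality gives $C^\circ=\End(P^\circ)$. Hence $\wh C=\End_U(P)$ for the reflexive module $P=\wt{P^\circ}$.
\end{proof}

\end{document}
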